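\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\E{{\mathbb E}}
\newcommand\N{{\mathbb N}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\HH{{\mathbb H}}
\newcommand\Aff{{\mathbb A}}
\newcommand\kk{{\Bbbk}}
\newcommand\CO{{\mathcal O}}
\newcommand\CK{{\mathcal K}}
\newcommand\CM{{\mathcal M}}
\newcommand\CN{{\mathcal N}}
\newcommand\CT{{\mathcal T}}
\newcommand\CG{{\mathcal G}}
\newcommand\GUE{{\mathsf{GUE}}}
\newcommand\Sum{{\mathsf{Sum}}}
\newcommand\Cov{{\mathsf{Cov}}}
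\newcommand\rd{{\mathrm d}}
\newcommand\ri{{\mathrm i}}
\newcommand\e{{\mathrm e}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\dv{\operatorname{div}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Differential Equations and Exact Expansions\\
for Polynomials in GUE Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu_n$ be the mean spectral distribution of an arbitrary selfadjoint
polynomial, with scalar or matrix coefficients, in independent
$\GUE(n,\frac1n)$ matrices. Its Cauchy transform $G_n(\lambda)$ is known
to have an asymptotic expansion $\sum_g\eta_g(\lambda)n^{-2g}$, which in
general diverges. We prove three exact results. First, $\mu_n$ satisfies
a linear differential equation whose order does not depend on $n$ and
whose coefficients are polynomials in $x$ and $n$. Thus every polynomial
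has a Harer--Zagier recursion. Second, for every non-real $\lambda$ the
expansion is resurgent, and for large $n$ the number $G_n(\lambda)$ equals
its Borel sum plus finitely many exponentially small Borel sums. The
density of $\mu_n$ is likewise a finite combination of Borel sums, at all
but finitely many points. Third, for large $\lambda$ outside finitely many
directions, the Borel sum alone equals $G_n(\lambda)$ for every $n\ge1$.
The tail of the density, which is invisible to all orders in $1/n$, is
given exactly by the difference of two lateral Borel sums.
\end{abstract}

\section{Introduction}

Voiculescu's theorem \cite{vo}, and its strong form due to Haagerup and
Thorbj{\o}rnsen \cite{ht1}, describe a polynomial in independent GUE
matrices in the limit of infinite size. Much of the later progress has
come from understanding how that limit is approached. Let
$p\in M_\ell(\C)\otimes\C\langle x_1,\ldots,x_r\rangle$ be selfadjoint, let
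$X^{(n)}$ be an $r$-tuple of independent $\GUE(n,\frac1n)$ matrices, and
define $\mu_n$ and $G_n$ by
\[
\int_\R g\,\rd\mu_n=\E\big\{\tr\big[g(p(X^{(n)}))\big]\big\},\qquad
G_n(\lambda)=\int_\R\frac{\mu_n(\rd x)}{\lambda-x},
\]
where $\tr$ is the normalized trace. There are compactly supported
distributions $\alpha_j$ such that
\begin{equation}\label{exp}
\int_\R g\,\rd\mu_n=\sum_{j=0}^k\frac{\alpha_j(g)}{n^{2j}}+O(n^{-2k-2})
\end{equation}
for every $k$ and every smooth $g$ that is bounded together with all its
derivatives. For $p(x)=x$ this is due to Ercolani and McLaughlin
\cite{em}. Haagerup and Thorbj{\o}rnsen \cite{ht2} gave a second proof and
raised the question for several matrices. It was answered by Parraud
\cite{pa}, and by a different method, which covers matrix coefficients, by
Chen, Garza-Vargas and van Handel \cite{cgv}. In particular $G_n(\lambda)$
has an asymptotic expansion
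\[
\eta(\lambda)=\sum_{g=0}^\infty\frac{\eta_g(\lambda)}{n^{2g}},\qquad
\eta_g(\lambda)=\alpha_g\Big(\frac1{\lambda-\cdot}\Big),
\]
which we call the genus expansion.

These results are asymptotic. The series $\eta(\lambda)$ generally
diverges, and all the $\alpha_j$ vanish outside the limiting spectrum,
although $\mu_n$ does not. For $p(x)=x$ there is exact information as
well. The proof in \cite{ht2} starts from the equation
\begin{equation}\label{gt}
n^{-2}h_n'''(x)+(4-x^2)h_n'(x)+xh_n(x)=0
\end{equation}
of G\"otze and Tikhomirov \cite{gt} for the density $h_n$ of $\mu_n$. On
moments, \eqref{gt} is the recursion of Harer and Zagier \cite{hz}. The
equation is derived from the explicit law of the eigenvalues, and, as
Parraud points out, no such law is available for a general polynomial. In
this paper we show that an exact theory nevertheless exists for every $p$.

Our first result (Theorem~\ref{ode}) is that there are polynomials
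$c_0,\ldots,c_N$, with $c_N\ne0$, which depend only on $p$ and satisfy
\begin{equation}\label{i1}
\sum_{j=0}^Nc_j(x,n)\frac{\rd^j}{\rd x^j}\mu_n=0,\qquad(n\in\N).
\end{equation}
Consequently the numbers $\alpha_g(x^k)$, which are weighted counts of
edge-coloured one-face maps of genus $g$, obey a linear recursion in
$(k,g)$ with a fixed number of terms. Moreover, $\mu_n$ has a real
analytic density $h_n$ outside a finite set $\Xi$ that does not depend on
$n$.

The second result concerns the Borel sums
\begin{equation}\label{sum}
\Sum_\theta\Phi(n)=n\int_0^{\e^{\ri\theta}\infty}\e^{-n\zeta}
\Big(\sum_{k\ge0}\Phi_k\frac{\zeta^k}{k!}\Big)\rd\zeta
\end{equation}
of formal series $\Phi=\sum_k\Phi_kn^{-k}$. The series in $\zeta$ is the
Borel transform of $\Phi$, and it is to be continued analytically along
the ray. We prove (Theorem~\ref{trans}) that for every non-real $\lambda$
the Borel transform of $\eta(\lambda)$ continues along all paths avoiding
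finitely many cosets of $2\pi\ri\Z$. For all $\theta$ in
$(-\frac\pi2,\frac\pi2)$ outside a discrete set, and all large $n$, we
obtain the identity
\begin{equation}\label{i2}
G_n(\lambda)=\Sum_\theta\eta(\lambda)(n)
+\sum_{j=1}^{j_0}\e^{-\omega_jn}n^{\beta_j}(\log n)^{k_j}\,
\Sum_\theta\Phi_j(n),\qquad\re\omega_j>0.
\end{equation}
The sum is finite and there is no error term. A similar finite formula
holds for $h_n(x)$ at every $x\notin\Xi$.

The third result (Theorem~\ref{exact}) is that the corrections in
\eqref{i2} disappear when $\lambda$ is large and stays away from finitely
many directions, and that $n$ then need not be large:
\begin{equation}\label{i3}
G_n(\lambda)=n\int_0^\infty\e^{-n\zeta}
\Big(\sum_{g\ge0}\eta_g(\lambda)\frac{\zeta^{2g}}{(2g)!}\Big)\rd\zeta,
\qquad(n=1,2,3,\ldots).
\end{equation}
So the coefficients in \eqref{exp} determine every $\mu_n$. This does not
follow from moments, since the moment problem for $\mu_n$ is indeterminate
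already for $p(x)=x^3$ and $n=1$. For small $\theta>0$ and large real $x$
we find moreover that
\begin{equation}\label{i4}
h_n(x)=\frac1{2\pi\ri}\big(\Sum_\theta\eta(x)(n)-\Sum_{-\theta}\eta(x)(n)\big),
\qquad(n=1,2,3,\ldots).
\end{equation}
In Section~\ref{higher} we extend \eqref{i1} and \eqref{i2} to products of
traces.

Equations of the type \eqref{i1} are known for the classical ensembles and
for other integrable models; see \cite{rf}, \cite{emo} and \cite{cd}. For
general polynomials, the closest earlier result known to us is that the
limit $\eta_0$ is algebraic (\cite{an}, \cite{ss}). The expectation that
genus expansions are completed by finitely or infinitely many ``instanton''
series comes from physics (\cite{da}, \cite{msw}). For one-matrix models
it was tested numerically at finite $n$ in \cite{csv}, and formal solutions
are constructed in \cite{krs}. We know of no earlier version of
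\eqref{i1} or \eqref{i2}--\eqref{i4} for general polynomials in several
matrices.

The proofs have three ingredients. In Section~\ref{fixed} we write the
expansion of the resolvent in the variance of the entries as a formal
Gaussian integral in a fixed number of variables, with $n$ as an exponent.
This is a form of the supersymmetry method \cite{ef} and of the duality of
Br\'ezin and Hikami \cite{bh}; we give a direct proof. In
Section~\ref{aux} we derive equations for such integrals from twisted
logarithmic de Rham complexes. The technique is Deligne's \cite{de}. Its
use for exponential integrals is developed in \cite{esy}, \cite{sas} and
\cite{ks}; see also \cite{sh}. The main point here is that these equations
give a recursion in $n$ whose coefficients are \emph{convergent} series in
$1/n$. The last ingredient is the classical summation theory of such
recursions. The method gives no useful bound on the order $N$ in
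\eqref{i1}, and it does not decide which of the possible exponents
$\omega_j$ actually occur in \eqref{i2}.

\section{A Gaussian formula in fixed dimension}\label{fixed}

In this section we let the variance vary independently of the size, and we
find a formula for the expansion of the resolvent in the variance.

\begin{definition}
By $\GUE(n,t)$ we mean the law on selfadjoint $n\times n$ matrices with
density proportional to $\exp(-\Tr X^2/2t)$. Throughout the paper
$u=1/t$ and $\tau=nt$. For a tuple $X$ of independent $\GUE(n,t)$ matrices
we put
\[
V(n,u,\lambda)=nt\,\E\big\{\tr\big[(\lambda-p(X))^{-1}\big]\big\},
\quad\mbox{so that}\quad G_n(\lambda)=V(n,n,\lambda).
\]
The derivative $\partial_u$ is taken with $n$ fixed, and $S$ denotes the
shift $n\mapsto n+1$ with $u$ fixed.
\end{definition}

For a power series $F$ on a Euclidean space with Laplacian $\Delta$, let
$\langle F\rangle=[\e^{t\Delta/2}F](0)$. This is the formal series in $t$
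obtained by taking Gaussian expectations term by term. By Wick's formula,
the formal counterpart of $V$ has the form
\[
\hat V=nt\big\langle\tr\big[(\lambda-p(X))^{-1}\big]\big\rangle
=\sum_{k\ge0}n\gamma_k(n,\lambda)t^{k+1},\qquad
\gamma_k(n,\lambda)=\sum_{0\le2g\le k}\gamma_{k,g}(\lambda)n^{k-2g}.
\]
The $\gamma_{k,g}$ belong to $\R(\lambda)$ and have poles only at
eigenvalues of $p(0)$. Thus $n$ may be regarded as an indeterminate or as
a complex number. We put
\[
\varphi(n,s,\lambda)=\sum_{k\ge0}n\gamma_k(n,\lambda)\frac{s^k}{k!}.
\]

\begin{lemma}\label{major}
Locally uniformly for $\lambda$ outside the spectrum of $p(0)$, there are
$C,\eps>0$ such that
\begin{gather}
\sum_g|\gamma_{k,g}(\lambda)|\,x^{k-2g}\le C\eps^k(x+k)^k,
\qquad(x\ge0,\ k\ge0),\label{maj1}\\
|\varphi(n,s,\lambda)|\le3C|n|\e^{2\eps|ns|},
\qquad(n\in\C,\ |s|\le\tfrac1{12\eps}).\label{maj2}
\end{gather}
For any given $\eps>0$ these bounds hold with $C=1$ when $|\lambda|$ is
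large.
\end{lemma}

\begin{proof}
Write $p=\sum_wp_w\otimes w$ and $(\lambda-p)^{-1}=\sum_wc_w\otimes w$ as
sums over words, and put $C=2\|(\lambda-p(0))^{-1}\|$. If
$C\sum_{w\ne\emptyset}\|p_w\|\varrho^{|w|}\le1$, then the Neumann series
gives $\sum_w\|c_w\|\varrho^{|w|}\le C$. Hence
$|\gamma_{k,g}|\le C\varrho^{-2k}e_g(k)$, where $e_g(k)$ is the number of
genus $g$ pairings of the sides of a $2k$-gon. By \cite{hz}, the sums
$b_k=\sum_ge_g(k)x^{k-2g}$ satisfy
\[
(k+1)b_k=(4k-2)xb_{k-1}+(k-1)(2k-1)(2k-3)b_{k-2},
\]
so $b_k\le4^k(x+k)^k$ by induction. This gives \eqref{maj1} with
$\eps=4\varrho^{-2}$. Any $\varrho$ is allowed when $|\lambda|$ is large.
Finally \eqref{maj2} follows from $(x+k)^k\le2^k(x^k+\e^kk!)$.
\end{proof}

\begin{lemma}\label{laplace}
Let $n\in\N$ and $\lambda\in\C\setminus\R$. Then $\varphi(n,\cdot,\lambda)$
extends holomorphically to a neighbourhood of $[0,\infty)$. On this
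half-line it has polynomial growth, as do its derivatives in $s$ and
$\lambda$, locally uniformly in $\lambda$. Moreover
\begin{equation}\label{lap}
V(n,u,\lambda)=\int_0^\infty\e^{-us}\varphi(n,s,\lambda)\,\rd s,\qquad(u>0).
\end{equation}
\end{lemma}

\begin{proof}
Adding a dummy variable if necessary, regard $\tr[(\lambda-p(X))^{-1}]$ as
a function on $\R^{2N}$. It is real analytic, and all its derivatives are
polynomially bounded. Its mean over a centred sphere is an even analytic
function of the radius. So its mean $H(s)$ over the sphere of radius
$\sqrt{2s}$ is holomorphic near $[0,\infty)$. Polar coordinates and partial
integration give
\[
V=\frac{nu^{N-1}}{(N-1)!}\int_0^\infty\e^{-us}s^{N-1}H(s)\,\rd s
=\int_0^\infty\e^{-us}\,\frac{n\,\partial_s^{N-1}(s^{N-1}H(s))}{(N-1)!}\,\rd s.
\]
As $t\to0$, the asymptotic expansion of $V$ is $\hat V$. Hence the last
fraction has the Taylor series $\varphi$.
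\end{proof}

Now let $A_1,\ldots,A_r\in M_d(\C)$, and put
$\mathsf D(B,X)=\det(B\otimes1_n-\sum_iA_i\otimes X_i)$ for
$B\in M_d(\C)$. Every complex quadratic form is a sum of squares, so there
are $C_1,\ldots,C_{m_0}\in M_d(\C)$ with
\[
\Delta_B:=\sum_i\sum_{a,b,c,e}(A_i)_{ab}(A_i)_{ce}
\frac{\partial^2}{\partial B_{ae}\partial B_{cb}}
=\sum_{l=1}^{m_0}\partial_{C_l}^2,
\]
where $\partial_{C_l}$ is the derivative in the direction $C_l$. Write
$C(y)=\sum_ly_lC_l$. For $\pi\in\mathfrak S_k$, let $c(\pi)$ be the number
of cycles and $P_\pi$ the associated permutation of tensor factors. Let
$\Lambda_k$ be the antisymmetrizing projection on
$(\C^d\otimes\C^d)^{\otimes k}$. Put
$K=\sum_iB^{-1}A_i\otimes(B'^{-1}A_i)^{\mathsf T}$ and
\[
\Pi(B,B')=\sum_{k=0}^{d^2}(-t)^k\sum_{\pi\in\mathfrak S_k}n^{c(\pi)}
\Tr\big[(P_\pi\otimes1)\Lambda_kK^{\otimes k}\big].
\]
Here $P_\pi\otimes1$ permutes only the first copies of $\C^d$.

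\begin{theorem}\label{dual}
For invertible $B,B'\in M_d(\C)$ and every $n\in\N$,
\[
\Big\langle\frac{\mathsf D(B',X)}{\mathsf D(B,X)}\Big\rangle
=\Big\langle\Big(\frac{\det(B'+\ri C(y'))}{\det(B+C(y))}\Big)^n
\,\Pi\big(B+C(y),B'+\ri C(y')\big)\Big\rangle .
\]
On the right the variable is $(y,y')\in\R^{2m_0}$.
\end{theorem}

\begin{proof}
For $\epsilon=\pm1$ and an invertible matrix $M$ with inverse $G$, we have
\[
\partial_{ab}\partial_{ce}(\det M)^\epsilon
=(G_{ba}G_{ec}-\epsilon G_{bc}G_{ea})(\det M)^\epsilon
=-\epsilon\,\partial_{ae}\partial_{cb}(\det M)^\epsilon.
\]
The Laplacian in $X$ is
$\Delta_X=\sum_{i,j,k}\partial_{(X_i)_{jk}}\partial_{(X_i)_{kj}}$. Applying
the identity above to block matrices, we get
$\Delta_X\mathsf D^\epsilon=-\epsilon\Delta_B\mathsf D^\epsilon$. Put
$\Delta'=\sum_{i,j,k}\partial_{(X_i)_{jk}}\partial_{(X'_i)_{kj}}$. All these
operators commute, so by Leibniz' rule the left hand side in the theorem
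equals
\[
\e^{t(\Delta_B-\Delta_{B'})/2}
\Big[\e^{t\Delta'}\frac{\mathsf D(B',X')}{\mathsf D(B,X)}\Big]_{X=X'=0}.
\]
It remains to show that the bracket is $(\det B'/\det B)^n\,\Pi(B,B')$.

The $k$'th derivative of $(\det M)^\epsilon$ in the directions
$-H_1,\ldots,-H_k$ is
\[
(\det M)^\epsilon\sum_{\sigma\in\mathfrak S_k}(-\epsilon)^{c(\sigma)}
\Tr\big[P_\sigma(GH_1\otimes\cdots\otimes GH_k)\big].
\]
We use this for both determinants, with permutations $\sigma$ and
$\rho^{-1}$, and transpose the second trace. Summation over the indices in
$\{1,\ldots,n\}$ produces the factor $n^{c(\sigma\rho^{-1})}$. Hence the
coefficient of $t^k$ in the bracket is $(\det B'/\det B)^n$ times
\[
\frac{(-1)^k}{k!}\sum_{\sigma,\rho\in\mathfrak S_k}
\operatorname{sgn}(\rho)\,n^{c(\sigma\rho^{-1})}
\Tr\big[(P_\sigma\otimes P_\rho)K^{\otimes k}\big].
\]
Substitute $\sigma=\pi\rho$. The sum over $\rho$ gives $k!\,\Lambda_k$,
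which vanishes for $k>d^2$.
\end{proof}

From now on $\kk$ denotes either the field $\C(\lambda)$, or the field $\C$
with $\lambda$ a fixed number outside the spectrum of $p(0)$.

\begin{corollary}\label{rep}
There are an even number $m$, an affine open set $U\subset\Aff^m_\kk$
containing $0$, and a unit $f\in\CO(U)$ with $f(0)=1$ and $\rd f(0)\ne0$,
for which the following holds. Put
\[
I(a)=t^{m/2}\langle af^n\rangle\in\kk[n][[t]]
\]
for rational functions $a$ regular at $0$. Then for some $c\in\N$ the
series $u^c\hat V$ is a finite $\kk[n,u]$-linear combination of series
$I(a)$ with $a\in\CO(U)$.
\end{corollary}

\begin{proof}
Repeated use of the identity
$\det(M_1+M_2M_3)=\det\left(\begin{smallmatrix}M_1&M_2\\-M_3&1\end{smallmatrix}\right)$
gives matrices $A_i$ and an affine function $B(\lambda)$ such that
$\det(\lambda-p(X))=\mathsf D(B(\lambda),X)$ for all $n$ and $X$. Apply
Theorem~\ref{dual} with $B=B(\lambda)$ and $B'=B(\lambda')$, and
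differentiate in $\lambda'$ at $\lambda'=\lambda$. This expresses
$\langle\Tr[(\lambda-p(X))^{-1}]\rangle$ as $\langle af^n\rangle$, where
$f$ is the quotient of determinants and $a$ is polynomial in $n$ and $t$.
The identity holds for all $n\in\N$, hence for an indeterminate $n$.

To arrange that $\rd f(0)\ne0$, introduce two more variables and multiply
$f$ by $1+y_{m-1}+\ri y_m$. The powers of this factor are harmonic, so the
expectation does not change. Let $U$ be the set where this factor and the
two determinants are non-zero.
\end{proof}

Put $q=\frac12\sum_{l=1}^my_l^2$. The following rules hold by Gaussian
partial integration and by homogeneity:
\begin{gather}
I(\partial_la)+nI(a\,\partial_lf/f)-uI(y_la)=0,\label{r1}\\
I(fa)=SI(a),\qquad I(qa)=-\partial_uI(a).\label{r2}
\end{gather}
When $\kk=\C(\lambda)$, we also have
\begin{equation}\label{r3}
\partial_\lambda I(a)=I(\partial_\lambda a)+nI(a\,\partial_\lambda f/f).
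\end{equation}

\section{Auxiliary differential and difference equations}\label{aux}

In this section we derive three kinds of equations for the formal series
$\hat V$. They will lead to \eqref{i1}, \eqref{i3} and \eqref{i2},
respectively.

\begin{definition}
A \emph{model} is a pair $(Y,D)$ with the following properties.
\begin{enumerate}
\item $Y$ is a smooth projective variety over $\kk$, birational to
$\Aff^m$ by a map that is an isomorphism near $0$.
\item $D$ is a simple normal crossings divisor on $Y$, and $0\notin D$.
\item $q$ and $f$ define morphisms $Y\to\mathbb P^1$.
\item The functions $q,f^{\pm1}$ and the forms
$a\,\rd y=a\,\rd y_1\wedge\cdots\wedge\rd y_m$, $a\in\CO(U)$, are regular on
$Y\setminus D$.
\end{enumerate}
We denote the polar divisor of $q$ by $P$.
\end{definition}

Models exist by resolution of singularities. Let $R$ be a Noetherian ring
with $\kk[t,\tau]\subset R\subset\kk(n,t)$, and let $E$ be a divisor
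supported on $D$. Consider the complex
\[
K_E^j=u^j\,\Omega_Y^j(\log D)(E+{*P})\otimes_\kk R,\qquad
\nabla=\rd+n\frac{\rd f}f-u\,\rd q,
\]
where $*P$ allows poles of any order along $P$. By \eqref{r1}, the
$\kk(n,t)$-linear map $a\,\rd y\mapsto I(a)\in\kk(n)((t))$ kills the
$\nabla$-exact germs at $0$. Restriction to the stalk at $0$ therefore
defines an $R$-linear map $I$ on the hypercohomology $\HH^m(Y,K_E)$. We
call its image $L_E$. It contains $I(a)$ whenever $a\,\rd y$ is a global
section of $\Omega^m_Y(\log D)(E+*P)$.

We shall use several times that the Koszul complex of a nowhere vanishing
section of a vector bundle is locally split exact.

\begin{lemma}\label{finite}
\begin{itemize}
\item[(i)] The $R$-module $L_E$ is finitely generated.
\item[(ii)] Let $D_1$ be a component of $D$, with multiplicity $\nu$ in
$\dv f$ and multiplicity $e$ in $E+D_1$. If $t(\nu n-e)$ is a unit in $R$,
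then $L_{E+D_1}=L_E$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Replacing $*P$ by $(i+j)P$ in degree $j$, we obtain subcomplexes
$K_{E,i}$, $i\ge0$, whose union is $K_E$. The quotient $K_{E,i+1}/K_{E,i}$
is supported on $P$, and on it $\nabla$ is multiplication by $-u\,\rd q$.
Near $P$ the function $q$ is a unit divided by a monomial, so there $\rd q$
is a nowhere vanishing section of $\Omega^1(\log D)(P)$. Hence the quotient
is acyclic, and $K_{E,0}\to K_E$ is a quasi-isomorphism. The terms of
$K_{E,0}$ are coherent sheaves tensored with $R$, and $Y$ is projective.
So its hypercohomology is finitely generated.

(ii) We may assume $D_1\not\subset P$. Take local coordinates adapted to
$D$, with $D_1=\{x_1=0\}$, and let $\xi=x_1\partial/\partial x_1$. By
Cartan's formula,
\[
\nabla\circ t\iota_\xi+t\iota_\xi\circ\nabla
=t\operatorname{Lie}_\xi+\,nt\,\xi(f)/f-\xi(q).
\]
On $K_{E+D_1}/K_E$ this operator is multiplication by $t(\nu n-e)$. So
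that quotient is acyclic.
\end{proof}

\begin{proposition}\label{formalode}
There are $c_j\in\R[\lambda,n,t]$, not all divisible by $nt-1$, such that
$\sum_{j=0}^Nc_j\partial_\lambda^j\hat V=0$.
\end{proposition}

\begin{proof}
Take $\kk=\C(\lambda)$ and $R=\kk(n,t)$. By Lemma~\ref{finite},
$L_E=L_0$ for all $E\ge0$, and this vector space is finite dimensional. It
contains $I(a)$ for all $a\in\CO(U)$. By \eqref{r3} it contains all the
$\partial_\lambda^j\hat V$, which are therefore linearly dependent. Clear
denominators, take real or imaginary parts, and cancel common factors.
\end{proof}

In the next statement the coefficients of a differential operator are
written on the left.

\begin{proposition}\label{ueq}
Let $\kk=\C(\lambda)$. There are $\chi\in\kk[s,\tau]$, monic in $s$, and
$b\in\kk[s,t,\tau]$ of smaller degree in $s$, such that
\begin{equation}\label{eu}
\chi(-\partial_u,\tau)\hat V=t\,b(-\partial_u,t,\tau)\hat V .
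\end{equation}
Every root $s$ of $\chi$ in the algebraic closure of $\kk(\tau)$ satisfies
\begin{equation}\label{lagr}
\partial_\tau s=\tau\,\partial_\tau z/z
\end{equation}
for some non-zero $z$ in that algebraic closure.
\end{proposition}

\begin{proof}
Take $R=\kk[t,\tau]$. Let $\Sigma'\subset Y\times\Aff^1$ be the zero set of
$\tau\,\rd f/f-\rd q$, viewed as a section of $\Omega^1(\log D)(P)$. It is
proper over the $\tau$-line and disjoint from $P\times\Aff^1$. Its image
under $(q,\tau)$ is therefore a closed subset of $\Aff^2$ that is finite
over the $\tau$-line.

Each curve in this image is dominated by an irreducible curve in $\Sigma'$.
At the generic point of the latter we have $\tau\ne0$. That point is not on
$\dv f$, because the form has a non-zero residue there. Restricting the
form to the stratum of $(Y,D)$ through this point, we see that
$\rd q=\tau\,\rd f/f$ along the curve. This is \eqref{lagr}. An isolated
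point of the image is a zero of a monic polynomial in $\kk[s]$, whose roots
satisfy \eqref{lagr} with $z=1$. So there is a monic $\chi_0(s,\tau)$ of
positive degree, all of whose roots satisfy \eqref{lagr}, such that
$\chi_0(q,\tau)$ vanishes on $\Sigma'$.

The operator $\mathfrak q=q-\partial_u$ commutes with $\nabla$, and
$I\circ\mathfrak q=-\partial_u\circ I$ by \eqref{r2}. Since
$\partial_u=-t(t\partial_t+\tau\partial_\tau)$ in the variables $(t,\tau)$,
the operator $\mathfrak q$ preserves $t^iK_E$ for each $i\in\Z$. It acts on
$t^iK_E/t^{i+1}K_E$ as multiplication by $q$. This quotient is the Koszul
complex of $\tau\,\rd f/f-\rd q$ on $(Y\setminus P)\times\Aff^1$. Its
cohomology sheaves are coherent and supported on $\Sigma'$, so some power
$\chi_0(q,\tau)^{N_0}$ kills its hypercohomology. The long exact sequence
now gives
\[
\chi_0(-\partial_u,\tau)^{N_0}\,t^iL_E\subset t^{i+1}L_E,\qquad(i\in\Z).
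\]

Choose $E$ and $i$ with $\hat V\in t^iL_E$. The submodule
$L'=\sum_jR\,\partial_u^j\hat V$ of $t^iL_E$ is generated by the terms with
$j<j_1$, for some $j_1$. By the Artin--Rees lemma,
$\chi_0(-\partial_u,\tau)^N\hat V\in tL'$ for some $N\ge j_1$. Moving the
coefficients of this operator to the left changes it by an operator with
coefficients in $tR$. So \eqref{eu} holds with $\chi=\chi_0^N$.
\end{proof}

The last kind of equation is adapted to the line $u=n$. Put $\kappa=n-u$.
Let $R_1$ be the ring obtained from $\C[\kappa,t]$ by inverting all the
elements
\[
t(n+e)=1+t(\kappa+e),\qquad(e\in\Q).
\]
It is Noetherian, contains $\tau$, and is stable under $\partial_u$ and
$S^{\pm1}$.

\begin{proposition}\label{diag}
Fix $\lambda\in\C$ outside the spectrum of $p(0)$, and let $c$ be as in
Corollary~\ref{rep}. There are an ideal $J\subset\C[s,z^{\pm1}]$, a
non-constant polynomial $\chi_1(s)\in J$, and a polynomial $Q$ with simple
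roots, such that:
\begin{itemize}
\item[(i)] There is $g_1\in J$ for which $(Q(z\e^{-s})-g_1(s,z))/\chi_1(s)$
is entire.
\item[(ii)] The series $u^ig(-\partial_u,S)(u^c\hat V)$, where $i\ge0$ and
$g\in J^i$, span a finitely generated $R_1$-module.
\end{itemize}
\end{proposition}

\begin{proof}
\textsf{Step I: choice of the model.} Put $\alpha=\rd f/f-\rd q$. Let
$\Sigma$ be its zero set as a section of $\Omega^1(\log D)(P)$ on some
model. This is a compact algebraic set, disjoint from $P$, from $\dv f$ and
from $0$. So $q$ and $f$ are constant on each connected component
$\Sigma_j$ of $\Sigma$. The function $F=f\e^{-q}$ is holomorphic and
non-zero near $\Sigma$, and $\alpha=\rd F/F$. Let $c_j$ be its value on
$\Sigma_j$. Let $H$ be the analytic divisor $\{F=c_j\}$ in a neighbourhood
of $\Sigma_j$. Outside $\Sigma$ the logarithmic form $\rd F$ does not
vanish. So there $H$ is reduced and smooth, and it has normal crossings
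with $D$.

We use embedded resolution in the following form. An analytic hypersurface
in a complex manifold can be given a simple normal crossings total
transform, over any relatively compact open set, by finitely many blow-ups
whose centres are smooth and lie over the points where it does not already
have simple normal crossings. (See \cite[\S12]{bm1} and \cite[\S3]{bm2};
the analytic version is stated in the introduction of \cite{bm2}.) Apply
this to $H\cup D$. Then blow up intersections of components until the
closure $H'$ of $H\setminus\Sigma$ is smooth. All centres lie over
$\Sigma$. They are compact, hence algebraic by Chow's theorem. Near the
preimage of $\Sigma_j$ we now have $\dv(F-c_j)=Z+H'$, where $Z$ is an
effective divisor lying over $\Sigma$. Adding the support of $Z$ to the
total transform of $D$, we get a new model, again denoted $(Y,D)$.

At a point over $\Sigma_j$, the function $F-c_j$ is a unit times either
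$x^{\mathbf a}$ or $x^{\mathbf a}w$. Here the monomial $x^{\mathbf a}$
defines $Z$, and $w$ is a further coordinate defining $H'$. In the first
case $x^{-\mathbf a}\rd F$ has a non-zero residue. In the second it has a
non-zero coefficient of $\rd w$. Hence, on $Y\setminus P$,
\begin{equation}\label{unit}
\mbox{$\alpha$ is a nowhere vanishing section of $\Omega^1(\log D)(-Z)$.}
\end{equation}

Let $J$ consist of all $g$ such that $g(q,f)$ is a section of $\CO(-Z)$
near $Z$. It contains a non-constant $\chi_1(s)$, because $q$ takes finitely
many values on $Z$. Let $Q$ have the distinct numbers among the $c_j$ as
simple roots. Write $Q(x)=\sum_kQ_kx^k$, let $r_k(s)$ be a polynomial
congruent to $\e^{-ks}$ modulo $\chi_1$, and put
\begin{equation}\label{g1}
g_1=\sum_kQ_kz^kr_k(s).
\end{equation}
Both $Q(F)$ and $\chi_1(q)$ are sections of $\CO(-Z)$ near $Z$. So
$g_1\in J$, which proves (i).

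\textsf{Step II: finiteness.} Take $R=R_1$. We have
$\nabla=\rd+\kappa\,\rd f/f+u\alpha$. So for each $b\ge0$ the sheaves
\[
\CK_b^j=\sum_{i=0}^{j+b}u^i\,\Omega^j(\log D)(E-iZ+*P)\otimes R_1
\]
form a complex, and $\CK_0\subset K_E$. For $b\ge1$ the quotient
$\CK_b/\CK_{b-1}$ has the terms
\[
u^{j+b}\,\Omega^j(\log D)(E-(j+b)Z+*P)\otimes R_1/tR_1,
\]
and its differential is multiplication by $u\alpha$. It is acyclic by
\eqref{unit}. Thus $I$ maps $\HH^m(Y,\CK_b)$ into $L_E$ for every $b$.

Choose $E$ to bound the poles of the finitely many forms $a\,\rd y$ from
Corollary~\ref{rep}. If $g\in J^i$, then $u^ig(q,f)a\,\rd y$ is a global
section of $\CK_i^m$, after $E$ has been enlarged along $\dv f$. By
Lemma~\ref{finite}(ii), such an enlargement does not change $L_E$. By
\eqref{r2} we conclude that
\[
u^ig(-\partial_u,S)I(a)\in L_E,\qquad(i\ge0,\ g\in J^i).
\]
Finally, commuting $g(-\partial_u,S)$ with $u$ or with $n$ replaces $g$ by
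$-\partial_sg$ or by $z\partial_zg$. Both of these lie in $J^{i-1}$, and
$n\in uR_1$. So all the series in (ii) lie in $u^{c'}L_E$ for one fixed
$c'$. That module is Noetherian.
\end{proof}

\section{The differential equation for the spectral distribution}

In this section we pass from $\hat V$ to $V$ and prove \eqref{i1}.

We first rewrite \eqref{eu} as an equation for $\varphi$. Let
$\Gamma(t,\tau)$ be the companion matrix of $\chi-tb$, so that
$\det(s-\Gamma(0,\tau))=\chi(s,\tau)$. Write $\Gamma=\sum_{k=0}^{k_0}\Gamma_k$,
with $k_0\ge1$ and $\Gamma_k$ homogeneous of degree $k$ in $(t,\tau)$. The
substitution $t^{k+1}\mapsto s^k/k!$ turns $-\partial_u$ into multiplication
by $s$, and it turns multiplication by $t$ into integration from $0$. Let
$\psi_0$ be the vector $(s^j\varphi)_{0\le j<\deg\chi}$, and let $\psi_k$ be
its $k$-fold integral from $0$. Then $s\psi_0=\sum_k\Gamma_k(1,n)\psi_k$,
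that is,
\begin{equation}\label{sys}
\psi_1'=(s-\Gamma_0)^{-1}\sum_{k=1}^{k_0}\Gamma_k(1,n)\psi_k,\qquad
\psi_k'=\psi_{k-1}\quad(2\le k\le k_0).
\end{equation}
Suppose $\lambda$ is neither a pole of $\Gamma$ nor an eigenvalue of $p(0)$.
Then \eqref{sys} continues $\varphi$, holomorphically in $(n,\lambda)$,
along every path from $0$ that afterwards avoids the roots of $\chi(s,0)$.
As $s\to\infty$, the matrix of the system tends to a constant nilpotent
matrix. So $\varphi$ grows \emph{subexponentially} in sectors at infinity:
it is $O(\e^{\epsilon|s|})$ for every $\epsilon>0$, locally uniformly in
$(n,\lambda)$.

Let $\Xi$ be the finite set of real numbers that are eigenvalues of $p(0)$,
or poles of $\Gamma$, or values of $\lambda$ at which distinct roots of
$s\chi(s,0)$ collide.

\begin{lemma}\label{boundary}
Let $x\in\R\setminus\Xi$. Then $V(n,u,\cdot)$ extends holomorphically from
the upper half-plane to a neighbourhood of $x$, for all $n\in\N$ and $u>0$.
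The extension is given by \eqref{lap}, with $[0,\infty)$ replaced by a path
$\gamma$ that differs from it by finitely many indentations and does not
depend on $n$ or $u$.
\end{lemma}

\begin{proof}
The distinct non-zero roots $s_j(\lambda)$ of $\chi(s,0)$ are holomorphic
in a small disc $W$ about $x$. Draw small disjoint discs about those
$s_j(x)$ that are positive. Shrink $W$ so that the corresponding
$s_j(\lambda)$ stay inside these discs, while the other roots stay away
from the discs and from $[0,\infty)$. There is a non-empty open set $W'$ in
the upper half of $W$ on which each of the former roots is constant, or
stays strictly above the real axis, or stays strictly below it.

Form $\gamma$ by following the boundary of each disc on the side opposite to
the root. For a constant root either side will do, since $\varphi$ is
holomorphic there for $\lambda\in W'$ by Lemma~\ref{laplace}. The integral
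along $\gamma$ is holomorphic on $W$. By Cauchy's theorem it equals $V$ on
$W'$, and hence on the upper half of $W$.
\end{proof}

\begin{lemma}\label{transfer}
Let $\mathcal L$ be a polynomial in $n,t,u,\partial_u,S^{\pm1}$. Let
$\lambda$ be non-real, or let $\lambda=x+\ri0$ with $x\notin\Xi$. If
$\mathcal L\hat V=0$ at this $\lambda$, then $\mathcal LV=0$ for all $u>0$
and all integers $n$ for which the shifts that occur are positive. The same
holds on $\C\setminus\R$ for identities that also involve $\lambda$ and
$\partial_\lambda$.
\end{lemma}

\begin{proof}
After multiplication by a power of $t$, we may assume that $u$ does not
occur in the coefficients. By Lemma~\ref{laplace} or Lemma~\ref{boundary},
$\mathcal LV$ is then the Laplace integral of a function that is holomorphic
along the path of integration. The Taylor series of that function at $0$ is
the image of $\mathcal L\hat V$ under $t^{k+1}\mapsto s^k/k!$. So the
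function vanishes.
\end{proof}

\begin{theorem}\label{ode}
Let $p$ be any selfadjoint polynomial with matrix coefficients.
\begin{itemize}
\item[(i)] There are $c_0,\ldots,c_N\in\R[\lambda,n]$, with $c_N\ne0$, such
that
\[
\sum_{j=0}^Nc_j(\lambda,n)\,G_n^{(j)}(\lambda)=0,
\qquad(n\in\N,\ \lambda\in\C\setminus\R).
\]
\item[(ii)] Each $\mu_n$ satisfies \eqref{i1} on $\R$ in the sense of
distributions. On $\R\setminus\Xi$ it has a real analytic density $h_n$.
\item[(iii)] Write $\int x^k\,\rd\mu_n=\sum_gM_{k,g}n^{-2g}$, and put
$M_{k,g}=0$ if an index is negative. There are finitely many polynomials
$P_{i,j}$, not all zero, such that
\[
\sum_{i,j}P_{i,j}(k)\,M_{k+j,g+i}=0,\qquad(k,g\in\Z).
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) Apply Lemma~\ref{transfer} to Proposition~\ref{formalode}, put $t=1/n$,
and multiply by a power of $n$. The coefficients do not all become zero,
since they are not all divisible by $nt-1$.

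(ii) As a distribution, $\mu_n$ is the limit of
$\frac1{2\pi\ri}(G_n(x-\ri\epsilon)-G_n(x+\ri\epsilon))$ as
$\epsilon\downarrow0$. So the claims follow from (i) and
Lemma~\ref{boundary}.

(iii) Let $M_k(n)$ be the $k$'th moment of $\mu_n$. As
$\lambda\to\ri\infty$ we have
$G_n(\lambda)\sim\sum_kM_k(n)\lambda^{-k-1}$, and this may be
differentiated term by term. The operator $\lambda^{b+j}\partial_\lambda^b$
contributes
\[
(-1)^b(k+j+1)\cdots(k+j+b)\,M_{k+j}(n)
\]
to the coefficient of $\lambda^{-k-1}$. For fixed $j$ these polynomials in
$k$ are linearly independent. So (i) gives a non-trivial relation
$\sum_jP_j(k,n)M_{k+j}(n)=0$ with polynomials $P_j$. Now separate the even
and odd powers of $n$ and compare coefficients.
\end{proof}

\begin{remark}
Rescale $\mu_n$ about any real point by any power of $n$, with any
normalization of the mass. Dividing the rescaled equation \eqref{i1} by the
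largest power of $n$ in it, we see that every vague limit satisfies a
non-trivial linear differential equation with polynomial coefficients. This
applies to the microscopic mean density at every edge, cusp or other
singular point.
\end{remark}

\section{Exact expansion for the Cauchy transform}\label{sectrans}

In this section we prove \eqref{i2}. We first show that $G_n(\lambda)$
satisfies a recursion in $n$ with convergent coefficients.

\begin{definition}
A sequence $(x_n)$ is \emph{of Birkhoff type} if, for all large $n$,
\[
x_n=b(n)\cdot\mathbf y(n),\qquad\mathbf y(n+1)=T(n)\mathbf y(n).
\]
Here $\mathbf y(n)$ is a vector of fixed dimension, $b$ is meromorphic at
$\infty$, $T$ is holomorphic at $\infty$, and $T(\infty)$ is invertible and
diagonalizable.
\end{definition}

Direct sums and tensor products show that these sequences form an algebra.
It is closed under complex conjugation.

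\begin{proposition}\label{birk}
The sequence $(G_n(\lambda))$ is of Birkhoff type if $\lambda$ is non-real,
and also if $\lambda=x+\ri0$ with $x\notin\Xi$.
\end{proposition}

\begin{proof}
Let $\CN$ be the $R_1$-span of the functions
\[
w_{i,g}=u^ig(-\partial_u,S)(u^cV),\qquad(i\ge0,\ g\in J^i),
\]
considered for $u>0$ and large integers $n$. It is stable under
$\partial_u$ and $S^{\pm1}$. By Proposition~\ref{diag} and
Lemma~\ref{transfer}, it is generated by the entries of a finite vector
$\mathbf w$ of such functions. Thus $\partial_u\mathbf w=A(\kappa,t)\mathbf w$
for a matrix $A$ over $R_1$.

At $u=n+v$ we have $\kappa=-v$ and $t=1/(n+v)$. For $v$ in a compact
interval, every element of $R_1$ is then holomorphic in $1/n$ near $0$.
Solving the differential equation in $v$, we get
\begin{equation}\label{transport}
\mathbf w(n,n+v)=\Theta(v,1/n)\,\mathbf w(n,n),
\end{equation}
where $\Theta$ is holomorphic in $1/n$ near $0$, uniformly in $v$.

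Let $\CO$ be the ring of convergent power series in $1/n$. Let $\CM$ be the
$\CO$-span of the entries of $\mathbf w(n,n)$, where sequences are
identified if they agree for large $n$. This module is finitely generated
and torsion free over a principal ideal domain, so it is free. By
\eqref{transport}, for $w\in\CN$ it contains the sequences
\begin{equation}\label{inM}
w(n,n+v)\quad\mbox{and}\quad\int_0^k\rho(v,1/n)\,w(n,n+v)\,\rd v,
\end{equation}
for any kernel $\rho$ that is continuous and is holomorphic in $1/n$ near
$0$. In particular $\CM$ contains $n^cG_n(\lambda)$. Since
$w(n\pm1,n\pm1)=(S^{\pm1}w)(n,n\pm1)$, the shift $\sigma$ of sequences maps
$\CM$ onto itself. It induces an invertible linear map of $\CM/n^{-1}\CM$.

We claim that $Q(\sigma)=0$ on this quotient. It suffices to check this on
$w_{i,g}(n,n)$. Write $w_{i,g}=u^iw$. Modulo $n^{-1}\CM$, the sequence
$Q(\sigma)w_{i,g}(n,n)$ equals $n^i\sum_kQ_kw(n+k,n+k)$. For any smooth
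function $h$, variation of constants for the operator $\chi_1(-\partial_u)$
gives
\[
h(u+k)=r_k(-\partial_u)h(u)+\int_0^k\rho(k-v)\,[\chi_1(-\partial_u)h](u+v)\,\rd v.
\]
Here $\rho$ is an exponential polynomial, and $r_k$ is the remainder of
$\e^{-ks}$ modulo $\chi_1$. We use these $r_k$ in \eqref{g1}, and find that
\begin{align*}
\sum_kQ_kw(n+k,n+k)&=[g_1(-\partial_u,S)w](n,n)\\
&\quad+\sum_kQ_k\int_0^k\rho(k-v)\,[S^k\chi_1(-\partial_u)w](n,n+v)\,\rd v.
\end{align*}
As $g_1g$ and $z^k\chi_1g$ lie in $J^{i+1}$, the functions in square brackets
lie in $u^{-i-1}\CN$. By \eqref{inM}, the right hand side lies in
$n^{-i-1}\CM$. This proves the claim.

Let $\mathbf y$ be a basis of $\CM$. Then $\sigma\mathbf y=T\mathbf y$ with
$T$ over $\CO$, where $T(\infty)$ is invertible and $Q(T(\infty))=0$. Since
$Q$ has simple roots, $T(\infty)$ is diagonalizable.
\end{proof}

\begin{definition}
Let $\Omega\ni0$ be a finite union of cosets of $2\pi\ri\Z$ in $\C$. A
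direction $\theta\in(-\frac\pi2,\frac\pi2)$ is \emph{regular} if the open
ray of argument $\theta$ misses $\Omega$. The other directions form a
discrete subset of this interval. A series $\Phi\in\C[[1/n]]$ is
\emph{$\Omega$-resurgent} if its Borel transform
\begin{enumerate}
\item converges near $0$,
\item continues analytically along every path from $0$ that afterwards
avoids $\Omega$,
\item grows at most exponentially in a sector about each regular direction.
\end{enumerate}
\end{definition}

For such a series and a regular $\theta$, the sum \eqref{sum} exists for
large $n$ and has the asymptotic expansion $\Phi$. Multiplication by a
convergent series preserves resurgence and commutes with $\Sum_\theta$. The
next proposition belongs to the classical theory of difference equations,
due to Birkhoff, \'Ecalle and others (see \cite{ps} and \cite{ka}). We
prove the form that we need.

\begin{proposition}\label{classical}
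Let $(x_n)$ be of Birkhoff type. Let $\Omega$ be the set of $\zeta$ for
which $\e^\zeta$ is a quotient of two eigenvalues of $T(\infty)$, and let
$\theta$ be regular.
\begin{itemize}
\item[(i)] For large $n$, the number $x_n$ is a finite sum of terms
\begin{equation}\label{term}
\e^{-\omega n}n^\beta(\log n)^k\,\Sum_\theta\Phi(n).
\end{equation}
Here $\e^{-\omega}$ is an eigenvalue of $T(\infty)$, $\beta\in\C$,
$k\in\N_0$, and $\Phi$ is $\Omega$-resurgent.
\item[(ii)] If $(x_n)$ has an asymptotic expansion $\Phi_0\in\C[[1/n]]$, then
$\Phi_0$ is $\Omega$-resurgent. Moreover $x_n-\Sum_\theta\Phi_0(n)$ is, for
large $n$, a finite sum of terms \eqref{term} with $\re\omega>0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Write $T=T_0(1+\Lambda/n+O(n^{-2}))$. Since $T_0$ is diagonalizable, a
change of basis of the form $1+C/n$ makes $\Lambda$ block diagonal with
respect to the eigenspaces of $T_0$. Let $\mathsf P$ be a spectral
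projection of one block of $\Lambda$. The change of basis $n^{\mathsf P}$
lowers the corresponding eigenvalue of that block by one, and it leaves
$T_0$ and the other eigenvalues of the diagonal blocks unchanged.
Alternating these two operations, we may assume that $\Lambda$ commutes with
$T_0$, and that no two eigenvalues of one block differ by a non-zero
integer.

The matrix $F(n)T_0^nn^\Lambda$ solves the recursion exactly when
\begin{equation}\label{gauge}
F(n)=\CT(n)F(n+1),\quad\mbox{where}\quad
\CT(n)F=T(n)^{-1}F\,T_0(1+\tfrac1n)^\Lambda .
\end{equation}
This equation has a formal solution $F=1+\sum_{k\ge1}F_kn^{-k}$. Indeed,
the off-diagonal blocks of the equation of order $n^{-k}$ determine those of
$F_k$. The diagonal blocks of the equation of order $n^{-k-1}$ determine
those of $F_k$, since $k+\operatorname{ad}\Lambda$ is invertible on them.

The tail $\sum_{k>N}F_kn^{-k}$ satisfies \eqref{gauge} with a convergent
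inhomogeneous term. Its image $\Psi$ under $n^{-k-1}\mapsto\zeta^k/k!$
vanishes to order $N$ and satisfies
\begin{equation}\label{volt}
\Psi(\zeta)=\big(1-\e^{-\zeta}\CT(\infty)\big)^{-1}
\Big(h_N(\zeta)+\int_0^\zeta\mathsf K(\zeta-\xi)\e^{-\xi}\Psi(\xi)\,\rd\xi\Big).
\end{equation}
Here $h_N$ and $\mathsf K$ are entire of exponential type, and $\mathsf K$
does not depend on $N$. As $\CT(\infty)$ is diagonalizable, the first factor
has only simple poles, and they lie in $\Omega$.

On a small disc about $0$, the integral operator in \eqref{volt} therefore
has norm $O(1/N)$ with respect to $\sup|\Psi(\zeta)/\zeta^N|$. The free term
vanishes to order $N$, because the formal solution does. So for large $N$
there is a holomorphic solution vanishing to order $N$. It equals the formal
one: the same $O(1/N)$ bound, applied to the lowest coefficient of the
difference, shows that this coefficient is zero.

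Away from $\Omega$, \eqref{volt} is a Volterra equation with holomorphic
data, and Picard iteration continues $\Psi$ along any path avoiding
$\Omega$. In a small sector about a regular ray, and away from $0$, the
first factor and $\e^{-\xi}$ are bounded. So $\Psi$ has exponential growth
there by Gronwall's inequality. Thus $F$ is $\Omega$-resurgent, and
$\Sum_\theta F$ solves \eqref{gauge}. It is invertible for large $n$. Hence
$\mathbf y(n)=\Sum_\theta F(n)\,T_0^nn^\Lambda\mathbf v$ for a constant vector
$\mathbf v$, and (i) follows.

(ii) Merge terms so that the triples $(\e^{-\omega},\beta\bmod\Z,k)$ are
distinct. Subtract $\Phi_0$ from the formal series of the class $(1,0,0)$.
Suppose that some class with $\re\omega\le0$ is left with a non-zero series.
Dividing by the size of the largest leading terms, we find that a
non-trivial linear combination of sequences $\e^{\ri an}n^{\ri b}$, with
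distinct pairs $(a\bmod2\pi,b)$ of real numbers, tends to $0$. This is
impossible, since these sequences are orthonormal for the mean
$\lim_N\frac1{\log N}\sum_{n\le N}\frac1n(\cdot)$. So the class $(1,0,0)$
carries the series $\Phi_0$, and all other classes that occur have
$\re\omega>0$.
\end{proof}

\begin{theorem}\label{trans}
Let $p$ be any selfadjoint polynomial with matrix coefficients.
\begin{itemize}
\item[(i)] For every $\lambda\in\C\setminus\R$ there is a finite union
$\Omega$ of cosets of $2\pi\ri\Z$ such that $\eta(\lambda)$ is
$\Omega$-resurgent. For every regular $\theta$, formula \eqref{i2} holds for
all large $n$, with $\Omega$-resurgent series $\Phi_j$.
\item[(ii)] For every $x\in\R\setminus\Xi$ there is such a set $\Omega$ with
the following property. For every regular $\theta$ and all large $n$, the
density $h_n(x)$ is a finite sum of terms of the form \eqref{term}.
\end{itemize}
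\end{theorem}

\begin{proof}
Part (i) follows from Propositions~\ref{birk} and \ref{classical} together
with \eqref{exp}. For (ii), note that
$h_n(x)=-\frac1\pi\operatorname{Im}G_n(x+\ri0)$ is of Birkhoff type.
\end{proof}

\begin{remark}
The numbers $\e^{-\omega}$ are roots of $Q$, that is, values of $f\e^{-q}$
on the set $\Sigma$ in the proof of Proposition~\ref{diag}. At a critical
point of $f\e^{-q}$ in $U$, the matrices $G=(B(\lambda)+C(y))^{-1}$ and
$G'=(B(\lambda)+\ri C(y'))^{-1}$ both solve the matrix Dyson equation
$G^{-1}=B(\lambda)-\sum_iA_iGA_i$. The corresponding exponent is, modulo
$2\pi\ri$,
\[
\omega=\mathsf a(G)-\mathsf a(G'),\qquad
\mathsf a(G)=\tfrac12\sum_i\Tr(A_iGA_iG)-\log\det G .
\]
One solution of the Dyson equation gives the limit $\eta_0$. The others
supply possible exponents for the corrections. Further exponents may come
from points of $\Sigma$ outside $U$.
\end{remark}

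\section{Summation of the genus expansion for large $\lambda$}

In this section we prove \eqref{i3} and \eqref{i4}. We continue \eqref{lap}
to complex $n$, and we control its growth in $n$ through the roots of the
polynomial $\chi$ from Proposition~\ref{ueq}.

Expand these roots as Puiseux series in $1/\lambda$ over the algebraic
closure of $\C(\tau)$. Let $\sigma_j\lambda^{a_j}$, $1\le j\le e_1$, be the
leading terms of the roots of positive degree, ordered so that
$a_1\ge\cdots\ge a_{e_1}>0$. Let $e_0$ be the number of remaining roots. The
series $\partial_\tau z/z$ contains no positive powers of $\lambda$. So
\eqref{lagr} shows that \emph{each $\sigma_j$ is a complex constant}. We
call a pair $(\vartheta,\theta)$ of real numbers \emph{admissible} if
\[
\theta\not\equiv\arg\sigma_j+a_j\vartheta\pmod{2\pi},\qquad(1\le j\le e_1).
\]

\begin{lemma}\label{roots}
Fix $\tau_0>0$ and a compact set of admissible pairs. There are $s_0\ge1$
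and $\lambda_0$ such that $\chi(s,\tau)\ne0$ whenever $|s|\ge s_0$,
$|\lambda|\ge\lambda_0$, $|\tau|\le\tau_0$, and $(\arg\lambda,\arg s)$ lies
in that compact set.
\end{lemma}

\begin{proof}
Put $\chi_*=s^{e_0}\prod_j(s-\sigma_j\lambda^{a_j})$ and
$\mathsf W=|s|^{e_0}\prod_j(|s|+|\lambda|^{a_j})$. By Vieta's formulas, the
coefficient of $s^{e_0+e_1-k}$ in $\chi-\chi_*$ has degree in $\lambda$ less
than $a_1+\cdots+a_k$ if $k\le e_1$. It has degree at most
$a_1+\cdots+a_{e_1}$ if $k>e_1$. These coefficients are polynomials in $\tau$
whose own coefficients are convergent Puiseux series. Hence
$\chi-\chi_*=o(\mathsf W)$ as $|s|,|\lambda|\to\infty$, uniformly for
$|\tau|\le\tau_0$. On the compact set of admissible pairs,
$|\chi_*|/\mathsf W$ is bounded away from zero.
\end{proof}

We shall use Nevanlinna's theorem (see \cite{so}). Suppose $\CG$ is
holomorphic in a half-plane $\re(n\e^{\ri\theta})>\varrho>0$, and that there
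\[
\Big|\CG(n)-\sum_{k<N}\Phi_kn^{-k}\Big|\le C^{N+1}N!\,|n|^{-N},\qquad(N\ge0).
\]
Then the Borel transform of $\Phi$ converges near $0$ and continues along
the ray of argument $\theta$. The integral \eqref{sum} converges to $\CG(n)$
throughout the half-plane.

\begin{proposition}\label{key}
Let $|\theta|<\frac\pi2$, and let $\mathsf I$ be a compact interval such
that $(\vartheta,\theta)$ is admissible for all $\vartheta\in\mathsf I$. If
$\arg\lambda\in\mathsf I$ and $|\lambda|$ is large enough, then
\[
\CG(n):=\int_0^{\e^{\ri\theta}\infty}\e^{-ns}\varphi(n,s,\lambda)\,\rd s
=\Sum_\theta\eta(\lambda)(n)
\]
for all complex $n$ with $\re(n\e^{\ri\theta})>0$.
\end{proposition}

\begin{proof}
Choose $\delta\in(0,\frac\pi4)$ so that all pairs in
$\mathsf I\times[\theta-\delta,\theta+\delta]$ are admissible, and put
$c_0=\sin\delta$. Take $s_0$ from Lemma~\ref{roots} with $\tau_0=4/c_0$. Fix
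$\lambda$ so large that this lemma applies, that $\lambda$ is not a pole of
$\Gamma$, and that Lemma~\ref{major} holds with $C=1$ and
$\eps=\min\{\frac{c_0}4,\frac1{12s_0}\}$. The constants below may depend on
$\lambda$.

By Lemma~\ref{major} and \eqref{sys}, $\varphi$ is entire in $n$, and it is
holomorphic and subexponential in $s$ on the sector
$|\arg s-\theta|\le\delta$. So $\CG$ is holomorphic in the stated
half-plane. For each $n$ there, we may turn the ray of integration within
the sector so that
\begin{equation}\label{turn}
\re(ns)\ge c_0|ns|\quad\mbox{on the ray.}
\end{equation}
In particular $\CG$ is bounded on bounded subsets of the half-plane that
stay away from $0$.

\textsf{Step I: growth in $n$.} By \eqref{sys}, the vector
$\boldsymbol\psi=(n^k\psi_k)_{k=1}^{k_0}$ satisfies
$\boldsymbol\psi'=n\,\mathsf M(s,1/n)\boldsymbol\psi$. The first block row of
$\mathsf M$ consists of the matrices $(s-\Gamma_0)^{-1}\Gamma_k(1/n,1)$, and
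the blocks just below the diagonal are identities. So $\mathsf M$ is
continuous when $|1/n|\le1$ and $s$ lies in the compact set formed by
$\infty$ and the part $|s|\ge s_0$ of the sector.

At $s=\infty$ the matrix $\mathsf M(s,0)$ is nilpotent. For finite $s$, an
eigenvector with eigenvalue $\xi\ne0$ has the form $(\xi^{-k}\mathbf v)_k$
with $\Gamma(0,1/\xi)\mathbf v=s\mathbf v$. Then $\chi(s,1/\xi)=0$, and
Lemma~\ref{roots} gives $|\xi|\le c_0/4$. By compactness and Cauchy's
formula,
\[
\|\exp(w\,\mathsf M(s,0))\|\le C_1\e^{c_0|w|/3},\qquad(w\in\C).
\]
Choose $w_0>0$ with $C_1\e^{c_0w_0/3}<\e^{c_0w_0/2}$. On a radial segment of
length $w_0/|n|$, the matrix $\mathsf M(s,1/n)$ differs from a constant
matrix $\mathsf M(s',0)$ by $o(1)$, uniformly as $|n|\to\infty$. So for large
$|n|$ the propagator along such a segment has norm at most
$\e^{c_0w_0/2}$. We start from the bound \eqref{maj2} at $|s|=s_0$, and
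recall that $\varphi$ is a component of $\psi_1'$. For large $|n|$ we obtain
\begin{equation}\label{growth}
|\varphi(n,s,\lambda)|\le C_2|n|^{k_0+1}\e^{c_0|ns|/2},
\qquad(|\arg s-\theta|\le\delta).
\end{equation}

\textsf{Step II: truncation.} Let $\varphi_*$ be the sum of the terms with
$k\le|n|$ in the series defining $\varphi$. By \eqref{maj1} we have
$|\varphi_*|\le|n|\e^{2\eps|ns|}$ for all $s$. For $|s|\le s_0$ we also have
\[
|\varphi-\varphi_*|\le|n|\sum_{k>|n|}(2\e\eps s_0)^k\le2|n|\,2^{-|n|}.
\]
Together with \eqref{turn} and \eqref{growth}, this shows that replacing
$\varphi$ by $\varphi_*$ changes the integral by $O(\e^{-c_1|n|})$, for some
$c_1>0$. Hence
\begin{equation}\label{trunc}
\CG(n)=\sum_{k\le|n|}\sum_g\gamma_{k,g}(\lambda)n^{-2g}+O(\e^{-c_1|n|}).
\end{equation}

\textsf{Step III: the remainder.} Taking $x=k$ in \eqref{maj1} gives
\begin{equation}\label{kk}
\sum_g|\gamma_{k,g}(\lambda)|\,k^{-2g}\le(2\eps)^k,\qquad(k\ge1).
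\end{equation}
So $\sum_k\gamma_{k,g}(\lambda)$ converges uniformly near $\lambda=\infty$.
Its Laurent series there is $\sum_jM_{j,g}\lambda^{-j-1}$, and hence it
equals $\eta_g(\lambda)$.

Compare the sum in \eqref{trunc} with $\sum_{g<N}\eta_g(\lambda)n^{-2g}$,
for $N\ge1$. The difference consists of the terms with $k\le|n|$ and
$g\ge N$, and the terms with $k>|n|$ and $g<N$. In both cases
$|n|^{-2g}\le k^{-2g}(k/|n|)^{2N}$. By \eqref{kk}, and since
$k^{2N}\le(2N)!\,\e^k$, the difference is at most
\[
\sum_{k\ge1}(2\eps)^k(k/|n|)^{2N}\le(2N)!\,|n|^{-2N}.
\]
Also $\e^{-c_1|n|}\le N!\,(c_1|n|)^{-N}$ for all $N$. So the hypothesis of
Nevanlinna's theorem holds for large $|n|$. After enlarging the constant, it
holds on each half-plane $\re(n\e^{\ri\theta})>\varrho>0$. As $\varrho$ is
arbitrary, the proposition follows.
\end{proof}

\begin{theorem}\label{exact}
Let $p$ be any selfadjoint polynomial with matrix coefficients.
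\begin{itemize}
\item[(i)] There is a finite subset of $(0,\pi)$ with the following property.
For every compact interval $\mathsf I\subset(0,\pi)$ disjoint from it, there
is $\lambda_0$ such that \eqref{i3} holds for all $n\in\N$ whenever
$|\lambda|\ge\lambda_0$ and $\arg\lambda\in\mathsf I$.
\item[(ii)] For every sufficiently small $\theta>0$ there is $x_0$ such that
\eqref{i4} holds for all $n\in\N$ and all $x\ge x_0$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Since all $a_j$ are positive, the pair $(\vartheta,0)$ is admissible for
all but finitely many $\vartheta\in(0,\pi)$. Apply Proposition~\ref{key}
with $\theta=0$, and \eqref{lap} with $u=n$.

(ii) Let $\theta\in(0,\frac\pi2)$ be so small that no $\sigma_j$ has a
non-zero argument in $[-\theta,\theta]$. Choose $\vartheta_0>0$ so small
that $(\vartheta,-\theta)$ is admissible for $|\vartheta|\le\vartheta_0$,
and that $(\vartheta_0,\theta')$ is admissible for all
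$\theta'\in[-\theta,0]$. The latter is possible because $a_j>0$. For
$n\in\N$ consider
\[
\int_0^{\e^{-\ri\theta}\infty}\e^{-ns}\varphi(n,s,\lambda)\,\rd s.
\]
This is holomorphic in $\lambda$ for $|\arg\lambda|\le\vartheta_0$ and
$|\lambda|\ge x_0$, where $x_0$ does not depend on $n$. When
$\arg\lambda=\vartheta_0$, Lemmas~\ref{major} and \ref{roots} allow us to
turn the ray to the positive axis. So there the integral equals
$G_n(\lambda)$. By analytic continuation it equals $G_n(x+\ri0)$ at real
$x\ge x_0$.

Proposition~\ref{key} now gives $G_n(x+\ri0)=\Sum_{-\theta}\eta(x)(n)$.
Complex conjugation gives $G_n(x-\ri0)=\Sum_\theta\eta(x)(n)$, and
\eqref{i4} follows by Stieltjes inversion.
\end{proof}

\begin{remark}
The left tail is obtained by applying (ii) to $-p$. If $\eta(x)$ had a
positive radius of convergence, the two sums in \eqref{i4} would coincide.
So the genus expansion diverges at every $x\ge x_0$ at which $h_n(x)\ne0$
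for some $n$.
\end{remark}

\section{Second and higher order statistics}\label{higher}

In \cite{ht2} the two-dimensional Cauchy transform of a single GUE matrix
is expanded as well. We close with the corresponding exact results for
several matrices. For selfadjoint polynomials $p_1,\ldots,p_l$ with matrix
coefficients, put
\[
G_n(\lambda_1,\ldots,\lambda_l)
=\E\Big\{\prod_{j=1}^l\Tr\big[(\lambda_j-p_j(X^{(n)}))^{-1}\big]\Big\},
\qquad(\lambda_j\in\C\setminus\R).
\]

\begin{theorem}
\begin{itemize}
\item[(i)] For each $j$ there is a non-zero differential operator in
$\lambda_j$, with coefficients in $\C[\lambda_1,\ldots,\lambda_l,n]$, which
annihilates $G_n(\lambda_1,\ldots,\lambda_l)$ for all $n\in\N$.
\item[(ii)] For fixed $\lambda_1,\ldots,\lambda_l$, the sequence
$G_n(\lambda_1,\ldots,\lambda_l)$ is of Birkhoff type. So is the joint
cumulant of the $l$ traces. Both therefore have the exact expansions of
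Proposition~\ref{classical}.
\end{itemize}
\end{theorem}

\begin{proof}
Let $V$ be $t$ times the corresponding expectation for $\GUE(n,t)$
matrices. A product of determinants is the determinant of a direct sum.
Apply Theorem~\ref{dual} to the direct sum of linearizations of the
$\lambda_j-p_j$, and differentiate once in each spectral parameter of the
numerator. This gives Corollary~\ref{rep} for the new series $\hat V$, with
$\kk=\C(\lambda_1,\ldots,\lambda_l)$ or with fixed $\lambda_j$.

The proofs of Propositions~\ref{formalode} and \ref{diag} use only that
corollary. The proofs of Lemma~\ref{laplace}, and of Lemma~\ref{transfer} for
non-real parameters, use only that the integrand is real analytic with
polynomially bounded derivatives. So the proofs of Theorem~\ref{ode}(i) and
Proposition~\ref{birk} apply. Finally, cumulants are polynomials in joint
moments, and the sequences of Birkhoff type form an algebra.
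\end{proof}

For scalar coefficients, Collins and Nagatsu \cite{cn} proved that
expectations of products of normalized traces of bounded smooth functions
have asymptotic expansions in $n^{-2}$. By Proposition~\ref{classical}(ii),
the resulting expansion of
\[
\Cov\big\{\Tr\big[(\lambda_1-p_1(X^{(n)}))^{-1}\big],
\Tr\big[(\lambda_2-p_2(X^{(n)}))^{-1}\big]\big\}
\]
is resurgent, and this covariance satisfies an identity of the form
\eqref{i2}.

\end{document}
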